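\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times}
\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\G}{\mathbb G}
\newcommand{\T}{\mathsf T}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Sx}{\sum\nolimits^*_x}
\newcommand{\Se}{\sum\nolimits^*_e}

\begin{document}
\title{Local algorithms are half-optimal for every problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the restriction to $T_d$ of any typical process on the regular tree $T_{2d-2}$ is a weak limit of factor of i.i.d.\ processes. Thus every local structure present in random $(2d-2)$-regular graphs can be built, with arbitrarily small error, by a local algorithm on $d$-regular graphs of large girth. The same holds for problems with random inputs, and there $2d-2$ is best possible for every $d\ge3$. For random constraint problems of arity $k$, local algorithms at density $\alpha$ do as well as the true optimum at density $k\alpha$, and the factor $k$ is best possible. We also characterize all finite-valued weak limits of factor of i.i.d.\ processes on $T_d$ by a mixing condition on percolation clusters.
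\end{abstract}

\section{Introduction}

By a classical theorem of Friedman and Ornstein \cite{FO}, a finite-valued stationary sequence is a factor of an i.i.d.\ sequence if its remote past and its remote future become independent in total variation. In this paper we develop a criterion of the same kind on the $d$-regular tree $T_d$. We use it to compare what exists in random graphs with what can be constructed on them.

The comparison is between two classes of invariant random colorings of $T_d$, introduced by Backhausz and Szegedy \cite{BS}. A process is \emph{local} if it is a weak limit of factor of i.i.d.\ processes, that is, of outputs of randomized local algorithms. It is \emph{typical} if it is a limit of colorings of random $d$-regular graphs. The classes are denoted by $L_d$ and $R_d$, and $L_d\subseteq R_d$.

Hatami, Lov\'asz and Szegedy \cite{HLS} conjectured that local algorithms can find every structure of random regular graphs. Gamarnik and Sudan \cite{GS} disproved this. Rahman and Vir\'ag \cite{RV} then showed that for independent sets and large $d$, local algorithms reach asymptotically one half of the optimum. A factor two also separates existence from the known algorithms for colorings \cite{ACO}, and it appears for induced matchings \cite{DK}. For random $k$-SAT the corresponding factor is of order $k/\log k$ \cite{CO,BH}. In each case an algorithm is analyzed for one problem, typically in a limit of large degree. We show that there is a general law behind these factors, valid for every problem and every degree.

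\begin{theorem}\label{half}
Let $d\ge3$ and $D\ge 2d-2$. The restriction of every process in $R_D$ to a subtree isomorphic to $T_d$ belongs to $L_d$.
\end{theorem}

For example, suppose that random $(2d-2)$-regular graphs map homomorphically to a fixed graph. Then every $d$-regular graph of large girth has such a map with few bad edges, and a local algorithm finds it. By \cite{RV} the factor two cannot be lowered. Theorem \ref{csp} extends the result to random constraints of any arity, again with optimal constants.

The idea is to split the edges of the random graph into two parts. Cut an edge of the first part, and let $\theta$ be the mutual information between the remote colors on its two sides, observed within the first part. An edge of the first part contributes at most $\theta$ to the entropy of this remote information. An edge of the second part costs at least $\theta$. Entropy is nonnegative, so $\theta=0$ when the second part is large enough. When $\theta=0$, the process can be assembled edge by edge.

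One of the aims of \cite{BS} was to find necessary conditions and sufficient conditions for membership in these classes. That paper gives entropy inequalities in one direction and a Dobrushin condition in the other. Later work includes a second moment criterion for typicality \cite{BBS} and the factor of i.i.d.\ threshold of the Ising model \cite{NSZ,OAI}. Factor of i.i.d.\ processes have trivial one-ended tails but may have nontrivial tails \cite{Ly,BGHV}. We show that our condition $\theta=0$, imposed on percolation clusters, is both necessary and sufficient for a process to be local (Theorem \ref{char}).

Section \ref{inv} contains the definitions and the remaining main statements. In Section \ref{glue} we construct the algorithm. In Section \ref{ent} we prove the entropy inequalities and deduce the theorems. Subsection \ref{last} is needed only for Theorem \ref{char}.

\section{Invariant processes}\label{inv}

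Let $k\ge2$. The bipartite tree $T_{d,k}$ has \emph{variables} of degree $d$ and \emph{constraints} of degree $k$. Thus $T_{d,2}$ is $T_d$ with a constraint in the middle of each edge. The edges of $T_{d,k}$ carry i.i.d.\ \emph{inputs} from a finite set, which may have one element. Let $J_a$ be the list of inputs at the constraint $a$.

A \emph{process} is an automorphism invariant pair $Z=(J,X)$, where $X$ colors the variables with finitely many colors. We put $Z_a=J_a$ and $Z_v=X_v$. For $d\le D$, a process on $T_{D,k}$ has a well defined restriction to $T_{d,k}$.

Let $\G_n$ be the configuration model on $n$ variables, with i.i.d.\ inputs. In it, the numbered ports of the variables are matched uniformly to the numbered positions of the constraints.

\medskip\noindent{\bf Local processes:} $Z$ is local if it is a weak limit of processes $(J,Y)$, where $Y$ is an equivariant function of $J$ and of further i.i.d.\ labels. One may require this function to have bounded radius.

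\medskip\noindent{\bf Typical processes:} $Z$ is typical if, along some sequence of $n$, there are colorings of $\G_n$ whose neighborhood statistics converge to those of $Z$ in probability.

\medskip
The set of statistics of all colorings of $\G_n$ is concentrated, by Azuma's inequality, as in \cite[Section 2.1]{BS}. Hence every sequence has a subsequence along which this set converges in probability to a deterministic set of typical processes. For $k=2$ and trivial inputs we recover $L_d$ and $R_d$.

\medskip\noindent{\bf Optimization problems:} A \emph{problem} consists of an input law and a payoff in $[0,1]$. The payoff of a constraint is a symmetric function of its $k$ pairs (input, color). Examples are $k$-SAT, systems of equations, colorings and diluted spin glasses. Let $\opt(d)$ be the upper limit of the expected maximal average payoff on $\G_n$. Let $\loc(d)$ be the supremum of the expected payoff over local algorithms on the limit tree. We define $\opt^P(\alpha)$ and $\loc^P(\alpha)$ in the same way for the Erd\H os--R\'enyi model, which has $\lfloor\alpha n\rfloor$ constraints on independent uniform $k$-tuples of variables.

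\begin{theorem}\label{csp}
(a) If $k=2$ and $d\ge3$, then every problem satisfies $\loc(d)\ge\opt(2d-2)$. For every $d\ge3$ there is a problem with $\loc(d)<\opt(2d-3)$.

(b) For all $k\ge2$ and $\alpha>0$, every problem satisfies $\loc^P(\alpha)\ge\opt^P(k\alpha)$. For every $0<c<k$ there are a problem and an $\alpha$ with $\loc^P(\alpha)<\opt^P(c\alpha)$.
\end{theorem}

In particular, if a random problem is satisfiable at density $k\alpha$, then for every $\varepsilon>0$ a local algorithm satisfies a $1-\varepsilon$ fraction of its constraints at density $\alpha$.

\subsection{Information across an edge}

Keep each constraint of $T_{d,k}$ with probability $p$, independently of each other and of $Z$. Let $\T$ be the component of the root. The root may be a variable $o$, a kept constraint $a$, or a randomly directed edge $e$ of a kept constraint.

For $e=(x,y)$ let $\bar e=(y,x)$, and let $C_e$ be the component of $x$ in $\T-e$. Let $C_{e,r}$ consist of its nodes at distance less than $r$ from $x$, and let $C_{e,\ge r}$ be the rest. Balls in $\T$ are denoted by $B_r(x)$, and
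\[B_r(e)=B_r(x)\cap B_r(y)=C_{e,r}\cup C_{\bar e,r}.\]

All entropies are conditional on the percolation. Inside an entropy, a set of nodes stands for the restriction of the process to it. The total correlation $\TC$ of several random variables is the relative entropy $\KL$ of their joint law with respect to the product of the marginals. We use the mass transport principle \cite{AL}. Starred sums denote expected totals per variable:
\[\Sx g(x)=\E g(o)+\frac{dp}{k}\,\E g(a),\qquad \Se g(e)=dp\,\E g(e).\]

\begin{definition}
Let $m_e^R$ be the $\sigma$-field generated by the inputs of all constraints in $C_e$ and the colors in $C_{e,\ge R}$. The process \emph{decouples at $p$} if $I(m_e^R;m_{\bar e}^R)\to0$ as $R\to\infty$.
\end{definition}

\begin{theorem}\label{char}
Let $d\ge3$. An invariant process on $T_d$ with finitely many values belongs to $L_d$ if and only if it decouples at every $p<1$.
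\end{theorem}

Decoupling implies
\begin{equation}\label{fin}
I(C_e;C_{\bar e})<\infty,
\end{equation}
because finitely many colors have bounded entropy. Let $m_e=\bigcap_R m_e^R$. Let $m$ be the analogous tail $\sigma$-field of the whole of $\T$, including its inputs. Put
\[\iota=I(m_e;m_{\bar e}),\qquad \theta=\TC(J_a,m_{e_1},\dots,m_{e_k}),\]
where $e_1,\dots,e_k$ are the edges entering $a$.

\begin{lemma}\label{tails}
Assume \eqref{fin}. Then $m=m_e\vee m_{\bar e}$. If $e$ starts at $x$, then $m_e$ is generated by the fields $m_g$ of the other edges entering $x$, together with $J_x$ when $x$ is a constraint. Moreover $I(m_e^R;m_{\bar e}^R)\downarrow\iota$ and $\iota\le\theta$.
\end{lemma}

\begin{proof}
The branches at a node or an edge have finite total correlation. So their joint law is absolutely continuous with respect to the product law. Under the product law, the tail of the union is generated by the tails of the branches, and this persists under absolute continuity. The convergence follows by applying the reverse martingale theorem to the density, which is in $L\log L$. Finally $\theta\ge I(m_{e_1};J_a,m_{e_2},\dots,m_{e_k})=\iota$.
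\end{proof}

\subsection{The entropy of the tail}

Following \cite{Bo,BC,BBS}, for a finite-valued labelling $W$ of the nodes we put
\[f_r(W)=\Sx H(B_r(x))-\Se H(B_r(e)).\]
We have $H(B_{r+1}(x))\le H(B_r(x))+\sum_{y\sim x}H(B_r(y)\mid B_r(x))$. Summing this gives
\begin{equation}\label{mono}
f_{r+1}(W)\le\Sx H(B_r(x))-\sum\nolimits^*_{e=xy}I(B_r(x);B_r(y))\le f_r(W)\qquad(r\ge0).
\end{equation}
Split each ball into its center and its branches. Under \eqref{fin}, the limit of $f_r(Z)$ is then
\begin{equation}\label{flim}
f(Z)=\Sx\big[H(Z_x\mid \T-x)-\TC(C_e:e\to x)\big]+\Se I(C_e;C_{\bar e}).
\end{equation}
The same formulas hold with all entropies conditioned on $m$, which defines $f(Z\mid m)$. For Markov chains, the difference in the next lemma is the complexity studied by M\'ezard and Montanari \cite{MM}.

\begin{lemma}\label{compl}
Under \eqref{fin},
\[f(Z)-f(Z\mid m)\le\frac{dp}{k}H(J_a)+\Big(p(d-1)-\frac{dp}{k}\Big)\theta.\]
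\end{lemma}

\begin{proof}
If $y_i$ is a function of $Y_i$ for each $i$, the chain rule gives
\begin{equation}\label{chain}
\TC((Y_i)_i)=\TC((y_i)_i)+\sum_i I\big(Y_i;(y_j)_{j\ne i}\mid y_i\big)+\TC\big((Y_i)_i\mid(y_i)_i\big).
\end{equation}
Apply this to the branches and their tails in each term of \eqref{flim}. At a constraint, first rewrite the bracket as $H(J_a)-\TC(J_a,C_{e_1},\dots,C_{e_k})$, and treat $J_a$ as a branch that equals its own tail.

By Lemma \ref{tails}, a directed edge produces the middle term $I(C_e;m_{\bar e}\mid m_e)$ twice: once at the edge, and once with the opposite sign at the node it enters. The term $H(X_o\mid\T-o)$ does not change when we condition on $m$. Therefore
\[f(Z)-f(Z\mid m)=\frac{dp}{k}\big(H(J_a)-\theta\big)+dp\,\iota-\TC(m_e:e\to o).\]
By looking at one fixed edge at $o$, the last total correlation is at least $p\iota$. Now use $\iota\le\theta$.
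\end{proof}

\section{Gluing dynamics and Markov approximations}\label{glue}

In this section we show that a process can be resampled locally once its tail is given, and that the resampling has large entropy. If the process decouples, the tail is not needed.

\begin{theorem}\label{sample}
Assume \eqref{fin}, and let $j\ge1$ and $\varepsilon>0$.

(a) If $Z$ decouples at $p$, there is a coloring $Y$, equivariant in the inputs, the percolation and i.i.d.\ labels, with the following property. The laws of $B_j(o)$ labelled by $(J,Y)$ and by $(J,X)$ are within $\varepsilon$ in total variation.

(b) Let $M_o$ be the conditional law of $X$ on $B_j(o)$ given $m$. There are $\ell$, $\delta>0$ and a function $M'_o$ of the labelled ball $B_\ell(o)$, with $\E\,d_{TV}(M_o,M'_o)\le\varepsilon$, such that the following holds. Take a labelled graph with the same degree bounds and a large number $n$ of variables, whose $\ell$-neighborhood statistics are within $\delta$ of those of $(\T,Z)$. Then it has a random coloring $Y$, independent at distances greater than $\ell$, such that
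\[H(Y)\ge n\big(f(Z\mid m)-\varepsilon\big),\qquad \frac1n\sum_v d_{TV}\big(\mathrm{Law}(Y|_{B_j(v)}),M'_v\big)\le\varepsilon.\]
\end{theorem}

The proof is in Subsection \ref{pfsample}. Sampling by inserting edges one at a time was used for colorings by Efthymiou \cite{Ef}; see also \cite{GZ} on sampling colorings under non-reconstruction. Our dynamics is arranged so that a failed insertion does not affect the success probability of any later one. In this section constraints carry a constant color.

\subsection{The gluing dynamics}

Let $G$ be a graph of bounded degree which is a tree or has large girth. A \emph{consistent family} of range $r$ consists of laws $\pi_x$ on the colorings of $B_r(x)$, such that the laws at the two ends of each edge $e$ have a common marginal $\pi_e$ on $B_r(e)$.

On the universal cover, the family has a unique \emph{Markov extension} $\tilde\pi$, under which the two sides of every edge $e$ are independent given $B_r(e)$. The marginal of $\tilde\pi$ on the $r$-neighborhood of a finite subtree is $\prod\pi_x/\prod\pi_e$, with products over that subtree.

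Fix $R$. Let $\beta_e$ be the total variation distance between the joint $\tilde\pi$-law of $C_{e,\ge R}$ and $C_{\bar e,\ge R}$ and the product of their laws. Let $K_e$ be the density of $\pi_e$ with respect to the product of its marginals on $C_{e,r}$ and $C_{\bar e,r}$. Let $h$ be the binary entropy function.

\begin{lemma}\label{gluing}
There is $\ell$, depending only on $r$, $R$ and the degree bound, such that if the girth exceeds $\ell$, then $G$ has a random coloring $Y$ with these properties.

(i) On a tree, $Y$ is equivariant in $\pi$ and i.i.d.\ labels. On a finite graph, it is independent at distances greater than $\ell$.

(ii) For $j\le r$, the law of $Y$ on $B_j(x)$ is within $\sum_{e\subseteq B_j(x)}\beta_e$ of the marginal of $\pi_x$.

(iii) If $G$ is finite and all $\pi_x$ are positive, then for every $\lambda>0$
\[H(Y)\ge\sum_xH(\pi_x)-\sum_eH(\pi_e)-\sum_e\big[\lambda\beta_e+\E_{\pi_e}(\log K_e-\lambda)^++3h(\beta_e)\big].\]
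\end{lemma}

\begin{proof}
\emph{States.} Let $F$ be a set of edges, called glued. We obtain $G_F$ from $G$ as follows. Delete every edge $xy\notin F$. Attach to $x$ a copy of the branch of the universal cover beyond $(x,y)$, and do the same at $y$. We call the attached trees virtual. A state is a set $F$ together with a coloring of $G_F$. Seen from a node $x$ of $G$, a state gives a coloring of the universal cover, the \emph{view} of $x$. We start with $F=\emptyset$ and independent views of law $\tilde\pi$.

\emph{Moves.} Let $e=xy$. Let $\xi$ be the part of the view of $x$ on its own side of $e$, at depth at least $R$. Let $\eta$ be the corresponding part of the view of $y$. Let $\kappa(\xi,\eta)$ be the density of the joint $\tilde\pi$-law of these two parts with respect to the product law. The \emph{real move} at $e$ succeeds with probability $\min(1,\kappa(\xi,\eta))$.

On success, we discard the two virtual trees at $e$, glue $e$, and sample $B_R(e)$ from $\tilde\pi(\cdot\mid\xi,\eta)$. On failure, $x$ draws $\eta'$ from the marginal law reweighted by $(\kappa(\xi,\cdot)-1)^+$. It writes $\eta'$ on its virtual tree and samples its copy of $B_R(e)$ from $\tilde\pi(\cdot\mid\xi,\eta')$. The node $y$ acts symmetrically.

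A \emph{virtual move} at an edge $g$ of a virtual tree resamples $B_R(g)$ and everything beyond $g$ from $\tilde\pi$, given the rest of the view. By the Markov property, both kinds of move read only colors within distance $R+2r$ of the edge.

Partition the edges into boundedly many rounds, so that edges of the same round are at distance more than $10(R+r)$. On a tree this can be done as a factor of i.i.d. In each round we make the real moves at its edges, and virtual moves at their copies in the other virtual trees. Along a ray only the first copy matters, and these moves do not interfere. Let $Y$ be the final coloring of $G$. Property (i) is clear.

\emph{The law of the views.} Suppose first that $G$ is a tree and that finitely many edges are treated, one at a time. We claim that every view has law $\tilde\pi$ at all times, and that distinct components of the forest of treated edges have independent states.

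Consider the step at $e=xy$ and a node $w$ on the side of $x$. Condition on the state of the component of $w$. If $w$ is not joined to $x$ by glued edges, its view undergoes the virtual move at $e$. Otherwise it undergoes the real move, and $\eta$ is an independent sample from its marginal law. Given $\xi$, the failure probability is
\[\beta(\xi)=\E_\eta(1-\kappa)^+=\E_\eta(\kappa-1)^+.\]
So the new far side has density $\min(1,\kappa)+(\kappa-1)^+=\kappa$. In both cases the view is transformed by the same kernel, and this kernel preserves $\tilde\pi$. This proves the claim.

There are boundedly many rounds, so a bounded part of a view depends only on boundedly distant moves. The claim therefore holds for bounded parts of views on any tree, and on any graph of large enough girth. In particular $e$ fails with probability $\beta_e$. On $B_j(x)$, the coloring $Y$ agrees with the view of $x$ unless an edge of this ball fails. This proves (ii).

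\emph{Entropy.} Define a finite measure $w_F$ on the colorings of $G_F$. It has weight $\prod_{x\in G}\pi_x/\prod_{e\in F}\pi_e$ on the nodes within distance $r$ of $G$, and it continues into the virtual trees by the Markov kernels of $\tilde\pi$. Let $\mathcal D$ be the relative entropy of the state with respect to $\bigoplus_Fw_F$. Initially $\mathcal D=0$. Virtual moves preserve $w_F$, so they do not increase $\mathcal D$.

Near an untreated edge $e$, the measure $w_F$ is the product of two independent $\tilde\pi$-laws, times factors that involve only $\xi$, $\eta$ and more distant nodes. The measure $w_{F\cup e}$ has a single $\tilde\pi$-law there, and the same remaining factors. Hence the image of $w_F$ under the real move is at most $w_{F\cup e}$ on success, and at most $w_F/(\beta(\xi)\beta(\eta))$ on failure. By data processing and Jensen's inequality, the move raises $\mathcal D$ by at most $2\beta_e\log(1/\beta_e)$.

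At the end, write $w_F=e^\Psi w_F^0$, where
\[\Psi=\sum_{x\in G}\Big(\log\pi_x-\sum_{e\to x}\log\pi_e|_{C_{e,r}}\Big)-\sum_{e\in F}\log K_e.\]
Then $w_F^0$ is counting measure on the colorings of $G$, times a probability kernel on the virtual trees. So $\mathcal D\ge-H(Y,F)-\E\Psi$. The views have the correct local laws, and therefore
\[-\E\Psi=\sum_xH(\pi_x)-\sum_eH(\pi_e)-\sum_e\E[\log K_e;\,e\notin F].\]
Here $K_e$ is evaluated in the view of one end of $e$. Since $H(F)\le\sum_eh(\beta_e)$, we obtain (iii).
\end{proof}

\subsection{Markov approximations}

Replacing a process by its Markov extension might create long range dependence. We show that this does not happen after a generic thinning. The first lemma is general.

\begin{lemma}\label{kink}
Let $(\mathcal L_s)$ and $(\mathcal L'_s)$, $0\le s\le1$, be filtrations with $I(\mathcal L_1;\mathcal L'_1)<\infty$. Let $\phi\ge0$ satisfy
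$\int_a^b\phi\le I(\mathcal L_b;\mathcal L'_b\mid\mathcal L_a,\mathcal L'_a)$ for all $a<b$. Then $\phi=0$ almost everywhere.
\end{lemma}

\begin{proof}
Let $P$ be the joint law, and let $K$ be its density with respect to the product law. Given $\varepsilon>0$, choose $P'$ with $\KL(P\|P')\le\varepsilon$ whose density is positive and depends only on a finite partition of each side. Let $u_s$ and $v_s$ be the vectors of conditional probabilities of these partitions given $\mathcal L_s$ and $\mathcal L'_s$. On $\mathcal L_s\vee\mathcal L'_t$, the density $K'_{st}$ of $P'$ is bilinear in $u_s,v_t$, and it is bounded above and below.

Fix $a<b$ and condition on $\mathcal L_a\vee\mathcal L'_a$. Let $Q$ be the product of the two conditional marginals of $P'$ at time $b$. Then
\[\frac{dP'}{dQ}=\frac{K'_{bb}K'_{aa}}{K'_{ab}K'_{ba}}=1+O(|u_b-u_a|\,|v_b-v_a|).\]
So $\chi^2(P'\|Q)\le cAB$, where $c$ depends only on $P'$ and
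\[A=\E[|u_b-u_a|^2\mid\mathcal L_a],\qquad B=\E[|v_b-v_a|^2\mid\mathcal L'_a]\le1.\]
The conditional mutual information is at most $\KL(P\|Q)$. By the variational formula for relative entropy, this is at most $2\KL(P\|P')+\chi^2(P'\|Q)$, all laws being conditional.

Apply this to the intervals $I_i$ of a dyadic partition. The conditional relative entropies have total expectation at most $\varepsilon$. Moreover
\[\E_P A_iB_i\le\lambda\,\E A_i\,\E B_i+\E_P[A_i;K>\lambda].\]
The sum $\sum A_i$ is the predictable variation of a martingale in the unit ball, so its second moment is at most $2$. Hence for some $\lambda$ independent of the partition,
\[\sum_i\Big(\int_{I_i}\phi-c\lambda\,\E A_i\,\E B_i\Big)^+\le3\varepsilon.\]
The numbers $\E A_i$ and $\E B_i$ are increments of monotone functions. Thus $\E A_i\,\E B_i/|I_i|\to0$ at almost every point as the partition is refined. Fatou's lemma gives $\int\phi\le3\varepsilon$.
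\end{proof}

Assume \eqref{fin}. To treat both parts of Theorem \ref{sample} at once, let $\mathcal E_e$ be generated by the inputs in $C_e$ in case (a), and let $\mathcal E_e=m_e$ in case (b). The field $\mathcal E=\mathcal E_e\vee\mathcal E_{\bar e}$ does not depend on $e\in\T$. Until the end of this section we condition on $\mathcal E$. In both cases the chain rule and Lemma \ref{tails} give
\begin{equation}\label{far}
I(C_{e,\ge R};C_{\bar e,\ge R}\mid\mathcal E)\to0\qquad(R\to\infty).
\end{equation}

Give the edges of $\T$ independent uniform labels, on which we also condition. Let $\T^s$ consist of the edges with label at most $s$. The conditional laws of $X$ on the $r$-balls of $\T^s$ form a consistent family. We write $\tilde I_r$ for mutual information under its Markov extension.

\begin{lemma}\label{markov}
For almost every $s$ there is a sequence $r\to\infty$ along which, in $\T^s$,
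\[\lim_{R\to\infty}\limsup_r\tilde I_r(C_{e,\ge R};C_{\bar e,\ge R})=0.\]
\end{lemma}

\begin{proof}
Write $C=C_e$ and $C'=C_{\bar e}$. When needed, a superscript shows the thinning level. By the Markov property and symmetry,
\begin{equation}\label{exc}
\tilde I_r(C;C')\le I(C_r;C'_r)+2\tilde I_r(C;C'\mid C_r).
\end{equation}
The set $C\setminus C_r$ is partitioned into the blocks $N_g=C_{g,r+1}\setminus C_{g,r}$. Here $g$ is $e$ or an edge of $C$ directed towards $e$. Reveal the blocks in order of distance from $e$. Given $C'$, $C_r$ and the earlier blocks, the Markov law of $N_g$ depends only on $B_r(g)$, which has been revealed. Hence
\[\tilde I_r(C;C'\mid C_r)\le\E\sum_g\big[H(N_g\mid B_r(g)\cap C)-H(N_g\mid B_r(g))\big].\]
Each term lives in one $r$-ball, so it can be computed for $X$ itself.

Put $\Phi_r(s,t)=I(C^s_{r+1};C'^{\,t}_r)-I(C^s_r;C'^{\,t}_r)$. The term $g=e$ equals $\Phi_r(s,s)$, which tends to $0$ by \eqref{fin}. For $g\ne e$, the term is the decrease of $I(N_g;C_{\bar g,r}\mid C_{g,r})$ caused by deleting $e$. By mass transport we may fix $g$ and sum over $e$. Russo's formula then shows that these terms add up to $s\,\partial_t\Phi_r(s,t)|_{t=s}$.

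The derivative $\partial_tI(W;C'^{\,t}_r)$ increases with $W$, since the increments in $t$ are conditional mutual informations. For $s\in[a,b]$ we have $C^s_{r+1}\subseteq C^b$ and $C^s_r\supseteq C^a_r$. Therefore
\[\int_a^b\partial_t\Phi_r(s,s)\,ds\le I(C^b;C'^{\,b}_r)-I(C^b;C'^{\,a}_r)-I(C^a_r;C'^{\,b}_r)+I(C^a_r;C'^{\,a}_r).\]
The right side tends to $I(C^b;C'^{\,b}\mid C^a,C'^{\,a})$. Let $\mathcal L_s$ be generated by the shape and labels of $C^1$, the field $\mathcal E_e$, and $X$ on $C^s$. Define $\mathcal L'_s$ in the same way. Fatou's lemma and Lemma \ref{kink} give $\liminf_r\partial_t\Phi_r(s,s)=0$ for almost every $s$.

Fix such an $s$. By \eqref{exc}, along a subsequence $\limsup\tilde I_r(C;C')\le I(C;C')$. Thus for every $j$,
\[\limsup_r\tilde I_r(C;C'\mid C_j)\le I(C;C')-I(C_j;C'_j)=:\varepsilon_j,\qquad\varepsilon_j\to0.\]
Truncate $C_{\ge R}$ and $C'_{\ge R}$ at depth $R+j$. For large $r$, the truncated sets have the same law under the Markov extension as under $X$. Restoring one branch $C_g$ that starts at depth $R$ adds at most $\tilde I_r(C_g;C_{\bar g}\mid C_{g,j})$ to their mutual information. By mass transport,
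\[\limsup_r\tilde I_r(C_{\ge R};C'_{\ge R})\le I(C_{\ge R};C'_{\ge R})+O_R(\varepsilon_j).\]
Let $j\to\infty$ and use \eqref{far}.
\end{proof}

\subsection{Proof of Theorem \ref{sample}}\label{pfsample}

Let $K$ be the conditional density of the two full sides of $e$ in $\T$ with respect to their product law $P_0$. For all $s$ and $r$, the density $K_e$ is a conditional expectation of $K$ under $P_0$. By convexity,
\[\E(\log K_e-\lambda)^+\le\E_0K(\log K-\lambda)^+.\]
Fix $\lambda$ so that this is small. By \eqref{flim} and martingale convergence, $f(Z\mid\mathcal E)$ computed in $\T^s$ tends to its value in $\T$ as $s\to1$. Fix $s$ close to $1$ for which Lemma \ref{markov} holds. By Pinsker's inequality we can choose $R$ and $r\ge j$ so that $\E[\lambda\beta_e+3h(\beta_e)]$ is as small as we wish.

In case (a), the family $\pi$ is an equivariant function of the inputs, the percolation and the edge labels. Parts (i) and (ii) of Lemma \ref{gluing}, applied in $\T^s$, finish the proof.

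In case (b), approximate $\pi_x$ by a function $\pi^0_x$ of a bounded labelled ball. Choose an $s$-thinning of the finite graph with typical statistics, and evaluate $\pi^0_x$ there. The result is almost consistent near almost all nodes.

We make it exactly consistent. Identify the colors with a cyclic group. For each conjugate pair of nontrivial characters supported in some $r$-ball, choose one such ball. Take the Fourier coefficients of $\pi^0$ there, multiplied by $1-\gamma$. These coefficients define a consistent family of signed measures. If the approximation is much better than $\gamma$, then at almost all nodes these measures are positive and within $2\gamma$ of $\pi^0_x$. Delete the other nodes and the nodes on short cycles, give them a fixed color, and pass to marginals.

Now apply Lemma \ref{gluing}. Its quantities are continuous functions of boundedly many $\pi_x$, so their averages are close to the tree values. Since $f_r\ge f$, part (b) follows. \qed

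\section{Entropy inequalities}\label{ent}

The next theorem is the heart of the paper. For $k=2$ it says that a typical process on $T_D$ decouples on percolation subtrees of branching number below $D/2$.

\begin{theorem}\label{main}
Let $Z$ be typical on $T_{D,k}$, and consider its restriction to $T_{d,k}$, where $2\le d\le D$. Assume that $k=2$ or $d=D$. If $dp<D$, then \eqref{fin} holds. If $p(d-1)<D/k$, then the restriction decouples at $p$.
\end{theorem}

We need a conditional form of the edge--vertex inequality of \cite{BS}. Give the constraints of $\G_n$ (of degree $D$) i.i.d.\ finite-valued seeds $U$. Fix $t\ge1$. Let $V_v$ be the ball of radius $2t$ around a variable $v$ in the universal cover, with its seeds and its port and position numbers. Let $V_a$ be the same for radius $2t+1$ around a constraint $a$. We write $\hat H$ for the entropy of an empirical distribution.

\begin{lemma}\label{ev}
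For any random labelling $\sigma$ of the variables by a fixed finite set,
\[\frac{H(\sigma\mid\G_n,U)}n\le\E\Big[\frac Dk\big(\hat H(J_a,\sigma_{v_1},\dots,\sigma_{v_k}\mid V_a)-H(J_a)\big)-(D-1)\hat H(\sigma_v\mid V_v)\Big]+o(1),\]
where $v_1,\dots,v_k$ are the neighbors of $a$.
\end{lemma}

\begin{proof}
Call $(\sigma_v,V_v)$ the mark of $v$. The type of $a$ consists of $J_a$, $U_a$, and the ports and marks of its neighbors. There are polynomially many empirical laws of types. For a fixed one, there are at most $e^{n\hat H(\mathrm{mark})}$ markings. For each marking there are at most $e^{(Dn/k)\hat H(\mathrm{type})}$ lists of types. The uniform matching realizes the ports and marks of a given list with probability $\exp(-Dn(\hat H(\mathrm{mark})+\log D)+o(n))$. Multiply by the probability of the inputs and seeds, and use Jensen's inequality. We find that the left side is at most the expectation of
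\[\frac Dk\big(\hat H(\mathrm{type})-H(J_a,U_a)\big)-D\log D-(D-1)\hat H(\mathrm{mark})+o(1).\]
In the limit, $V_v$ consists of $D$ independent branches of some entropy $b$. Thus $H(V_v)=Db$ and $H(V_a)=H(U_a)+k\log D+k(D-1)b$. These contributions cancel, and the conditional entropies remain.
\end{proof}

We will use the seeds to select the kept constraints, independently of the process. In the limit, the right side of Lemma \ref{ev} is then
\[H(\sigma_o)-\frac Dk\TC(J_a,\sigma_{v_1},\dots,\sigma_{v_k}),\]
conditionally on the selection. Suppose that $\sigma_v$ is the restriction of a labelling $W$ to the ball $B_r(v)$ of the kept forest, where $r\ge1$ and $W_a$ determines $J_a$. At a kept constraint, submodularity gives
\[H(B_{r+1}(a))\le H(B_r(a))+\sum_i\big[H(B_r(v_i))-H(B_r(av_i))\big].\]
So the right side of Lemma \ref{ev} is at most
\begin{equation}\label{split}
f_r(W)-\frac{dp}kH(J_a)-\frac{D-dp}{k}\,t_r(W),
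\end{equation}
where $t_r(W)$ is the mean of $\TC(J_a,\sigma_{v_1},\dots,\sigma_{v_k})$ at a constraint that is not kept.

\begin{proof}[Proof of Theorem \ref{main}]
Take colorings $X_n$ of $\G_n$ that model $Z$. We may assume that they do not depend on the port and position numbers. The seeds are sampled independently.

If $d<D$, then $k=2$, and we first select a subgraph of maximum degree $d$ in which almost all degrees equal $d$. To do so, take an almost maximum matching $d$ times, removing its edges each time. This can be done with bounded radius and any prescribed accuracy \cite{NO,EL}. The matchings are almost perfect, because the graphs are almost regular and have few short cycles. If $d=D$, select all constraints. Then keep each selected constraint with probability $p$. The kept graph, labelled by $(J,X_n)$, has statistics as close as we wish to those of $(\T,Z)$.

Consider a constraint $a$ that is not kept. Each of its neighbors has $d-1$ or $d$ other selected constraints. So the components of $v_1,\dots,v_k$ contain subtrees distributed as the $k$ branches at a kept constraint. By invariance, $Z$ has the same law on these subtrees together with $a$ as it has around a kept constraint.

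First apply \eqref{split} with $W=Z$. The expression is nonnegative, and $f_r(Z)\le f_0(Z)$. If $dp<D$, then $t_r(Z)$ is bounded in $r$. By the previous paragraph this gives \eqref{fin}.

Now assume $p(d-1)<D/k$, which implies $dp<D$. Define $Z^*$ by resampling the colors of each kept component given its tail $m$, independently in different components. On one component, $Z^*$ has the law of $Z$. Every tail event has the same value for $Z$ and $Z^*$ almost surely. The tail of a component contains the tails of its subtrees. Hence
\[f_r(Z^*)=f_r(Z),\qquad\lim_{r\to\infty}t_r(Z^*)\ge\theta.\]

Fix $r$ and $\varepsilon$. Apply Theorem \ref{sample}(b) with $j=r$ to the kept graph, choosing the accuracy of the selection after $\ell$ and $\delta$. Let $\sigma_v$ be the restriction of $(J,Y)$ to $B_r(v)$. Then
\[H(\sigma\mid\G_n,U)\ge H(Y\mid\G_n,U,X_n)\ge n\big(f(Z\mid m)-\varepsilon-o(1)\big).\]
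The coloring $Y$ has bounded range of dependence in the kept graph. So its empirical statistics concentrate, and it is independent around the $k$ neighbors of almost every constraint that is not kept. Take $t$ so large that $V_a$ determines all the selections involved. The empirical laws in Lemma \ref{ev} are then within $O(\varepsilon)$ of those given by $Z^*$. The resulting error in the conditional entropies tends to $0$ with $\varepsilon$, uniformly in $t$.

Let $n\to\infty$, then $\varepsilon\to0$, then $r\to\infty$. From \eqref{split} we get
\[f(Z\mid m)\le f(Z)-\frac{dp}kH(J_a)-\frac{D-dp}k\,\theta.\]
Together with Lemma \ref{compl}, this says $0\le(p(d-1)-D/k)\theta$. Hence $\theta=0$, and the process decouples by Lemma \ref{tails}.
\end{proof}

\subsection{Entropy inequalities and optimization problems}

\begin{proof}[Proof of Theorem \ref{half}]
Let $k=2$ and $D\ge2d-2$. Every $p<1$ satisfies $p(d-1)<D/2$. By Theorems \ref{main} and \ref{sample}(a), factors approximate the restriction on the balls of the percolation components. Let $p\to1$. This argument allows arbitrary inputs.
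\end{proof}

\begin{proof}[Proof of Theorem \ref{csp}]
\emph{The inequalities.} By concentration, some typical process on $T_{D,k}$ has expected payoff $\opt(D)$. Restriction does not change the expected payoff. So the inequality in (a) follows from the previous proof.

For (b), take $D$ large and put $x=k\alpha/D$. Enlarge the inputs so that each constraint is \emph{active} with probability $kxe^{-kx}$; for instance, require a flag on each of its edges. Inactive constraints get payoff $0$. The active constraints of $\G_n$ sample their ports without replacement. So they can be coupled with the Erd\H os--R\'enyi model of density $k\alpha$, up to an $O(1/D)$ fraction of the constraints. Thus some typical process has payoff at least $\opt^P(k\alpha)-O(1/D)$ per active constraint. Theorems \ref{main} and \ref{sample}(a) apply with $d=D$ and $p=1/k$. They give a local algorithm with almost the same payoff on the kept active constraints.

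We run this algorithm on the Poisson tree of density $\alpha$. Each edge picks a uniform port in $\{1,\dots,D\}$ at its variable. We drop the constraints that share a port with another one, which is an $O(1/D)$ fraction. In each remaining component, every port independently carries a constraint with probability $xe^{-kx}$. This is the law of the kept active constraints. Each variable simulates its inactive constraints, and the trees behind them, with its own randomness. Letting $D\to\infty$ proves the inequality.

\emph{Sharpness.} We use an overlap argument in the spirit of \cite{GS}. The colors are vectors in $\mathbb F_Q^u$. The input of an edge $e$ is a uniform matrix $A_e\in\mathbb F_Q^{k\times u}$ and a uniform vector $b_e\in\mathbb F_Q^k$. A constraint has payoff $1$ if $\sum_{e=av}(A_eX_v+b_e)=0$, and payoff $0$ otherwise.

Suppose that all variables have degree at most $u$. Using the edges, match the scalar equations to distinct scalar unknowns. The matched coefficients are independent and uniform, given all other coefficients. Build a nonsingular principal minor greedily. Each equation can be added with probability $1-1/Q$. So the expected optimum is at least $1-k/Q$.

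For (a), take $k=2$ and $u=2d-3$. Then $\opt(2d-3)\ge1-2/Q$. For small $\delta$, with high probability every set of $(\delta+o(1))n$ variables of the random $d$-regular instance meets at least $\gamma\delta n$ constraints, where $\gamma=d-5/4$. It also meets at most a quarter of all constraints. Note that $k\gamma>u$.

Suppose that a bounded radius algorithm has payoff greater than $1-\eta$. Run it twice, resampling each $b_e$ with probability $s$ in between. The density of the support of the difference $y$ of the outputs converges in probability to a continuous function of $s$. This function vanishes at $0$. It exceeds $\delta$ at $1$, because the first output satisfies only about a $Q^{-k}$ fraction of the new constraints. Choose $s$ where it equals $\delta$.

Let $N$ be the number of constraints. The vector $y$ satisfies the difference of the two systems on all but $2\eta N$ constraints. For a fixed $y$, each constraint that meets its support holds with probability $Q^{-k}$ over the matrices, independently. So the probability that such a $y$ exists is at most
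\[o(1)+2^{n+N}Q^{(u-k\gamma)\delta n+2k\eta N+o(n)}.\]
This tends to $0$ for a small $\eta$ independent of $Q$ and all large $Q$. Hence $\loc(d)\le1-\eta<1-2/Q$.

For (b), choose $c<c'<c''<k$, and put $u=\lceil c'k\alpha\rceil$ and $\gamma=c''\alpha$. At density $c\alpha$, the fraction of constraints that meet a variable of degree above $u$ tends to $0$ as $\alpha\to\infty$. So $\opt^P(c\alpha)\ge1-k/Q-o_\alpha(1)$. At density $\alpha$, the two expansion bounds above hold for a fixed small $\delta$ and all large $\alpha$, by Chernoff's inequality. The same argument gives $\loc^P(\alpha)\le1-\eta$, with $\eta$ independent of $\alpha$ and $Q$.
\end{proof}

\subsection{Entropy inequalities and local processes}\label{last}

We now prove Theorem \ref{char}. Sufficiency follows from Theorem \ref{sample}(a) by letting $p\to1$. For necessity we show that weak dependence between tails cannot survive percolation. Below, $\lesssim$ hides absolute constants, and $\psi(x)=|x|\log(1+|x|)$. This function is convex and satisfies $\psi(2x)\le4\psi(x)$. For $x\ge0$, the value $\psi(x-1)$ is comparable to $x\log x-x+1$.

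We use Shearer's inequality in the following form \cite{MT}. If $Q$ is a product measure and a random set $S$ contains each coordinate with probability at most $\rho$, then $\E_S\KL(\nu_S\|Q_S)\le\rho\,\KL(\nu\|Q)$. The next lemma is a version for almost independent variables.

\begin{lemma}\label{shearer}
Let $(Y_w)$, $w\in\partial=\partial_1\sqcup\partial_2$, have total correlation $\tau$. Let $S\subseteq\partial$ be an independent random set as above, and let $S_i=S\cap\partial_i$. Let $K_S$ be the density of $(Y_{S_1},Y_{S_2})$ with respect to the product of its two marginals, and let $K=K_\partial$. For fixed $|\partial|$ and $M\ge2$, as $\tau\to0$,
\[\E_SI(Y_{S_1};Y_{S_2})\lesssim\rho\,I(Y_{\partial_1};Y_{\partial_2})+\E[\log(1+K_S);K>M]+o(\tau).\]
\end{lemma}

\begin{proof}
Put $I=I(Y_{\partial_1};Y_{\partial_2})\le\tau$. Let $P_i$ be the law of $Y_{\partial_i}$, let $\E_0$ refer to $P_1\otimes P_2$, and write $u_S=\E_0[u\mid Y_S]$. Let $Q$ be the product of the one-variable marginals on $\partial_1$. For $A\subseteq\partial_1$, let $\Lambda_A$ be the density of $Y_A$ with respect to $Q$. Then $\E_Q\psi(\Lambda_A-1)\lesssim\tau$.

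Let $E'$ be the event that some $\Lambda_A$ lies outside $[\tau^{1/4},\tau^{-1/4}]$. Let $E$ be the event that $E'$ fails but some $\Lambda_A$ lies outside $[1/2,2]$. Then $P_1(E')=o(\tau)$ and $P_1(E)=O(\tau)$. Split $K-1=u^1+u^2+u^3+u^4$ according to the events $\{K>M\}$, $E'\cap\{K\le M\}$, $E\cap\{K\le M\}$ and the rest. It suffices to bound each $\E_S\E_0\psi(u^i_S)$.

Since $0\le u^1\le K$, the first term is at most $\E[\log(1+K_S);K>M]$. The second is $o(\tau)$ by Jensen's inequality.

For $u^3$ we may replace $S_2$ by $\partial_2$. Let
\[F_A=\{\Lambda_A\ge\tau^{1/4},\ P_1(E\mid Y_A)>\tau^{1/4}\},\]
so that $Q(F_A)=O(\tau^{1/2})$. Outside $F_{S_1}$ we have $\psi(u^3_S)\le M^2\tau^{1/4}P_1(E\mid Y_{S_1})$, which contributes $o(\tau)$. On $F_{S_1}$ the contribution is at most $z\,\nu(F_{S_1})$. Here $z=\E_0\psi(u^3)\lesssim I$, and $\nu$ is the first marginal of $z^{-1}\psi(u^3)\,P_1\otimes P_2$. We may assume $z\ge\tau^2$, and then $\KL(\nu\|Q)\le3\log(1/\tau)$. For every $A$,
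\[\nu(F_A)\log(1/Q(F_A))\le\KL(\nu_A\|Q_A)+\log2.\]
So Shearer's inequality gives $\E_S\nu(F_{S_1})\lesssim\rho+o(1)$.

On the support of $u^4$ all $\Lambda_A$ lie in $[1/2,2]$. Put $g=\Lambda_{\partial_1}u^4$. Then $\E_0\psi(u^4_S)\lesssim\E\psi(g_S)$, where all expectations of $g$ refer to $Q\otimes P_2$. Let $\bar g=\E_Qg$, a function of $Y_{\partial_2}$. For fixed $Y_{\partial_2}$ we have $\E_Q|g|\le2$. Apply Shearer's inequality to the densities proportional to $1+g^+$ and $1+g^-$. This gives
\[\E_S\E\psi((g-\bar g)_S)\lesssim\rho\,\E\psi(g)\lesssim\rho I.\]
Finally, $\bar g_S=-\E_0[u^1_S+u^2_S+u^3_S\mid Y_{S_2}]$, which is covered by the first three bounds.
\end{proof}

From now on we work on $T_d$, so constraints are edges and there are no inputs.

\begin{lemma}\label{sparse}
For every $R$ there is $\delta>0$ with the following property. Let an edge set $B$ of density less than $\delta$ and integrable weights $\omega\ge0$ on the directed edges be jointly invariant. Assume that they can be jointly approximated in $L^1$ by block factors of typical processes. Then
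\[\E\Big[1_{e\in B}\min_{i=1,2}\sum_{w\in\partial_i}\omega_w\Big]\le4\,\E\omega_e.\]
Here $\partial_1,\partial_2$ are the sets of edges on the two sides of $e$ that start at distance $R$ from $e$ and point towards it.
\end{lemma}

\begin{proof}
By approximation we may work with bounded weights on a random regular graph. Fix a small $\gamma$. If $\delta$ is small, then with high probability every subgraph of the $R$-neighborhood of $B$ has at most $1+\gamma$ times as many edges as vertices. By Hall's theorem and the integrality of the bipartite matching polytope, this neighborhood has a random partial orientation with all out-degrees at most $1$, in which each edge is oriented with probability at least $1-\gamma$.

For $e\in B$, with probability at least $1/2$ all edges within distance $R$ of $e$ are oriented. In that case all those behind $e$ point towards $e$. A directed edge leads in $R$ steps to at most one edge. So the sum of the minima over $B$ is at most twice the total weight.
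\end{proof}

\begin{proof}[Proof of necessity in Theorem \ref{char}]
Let $X$ be local, and fix $p<q<1$. Couple the two percolations monotonically. Tails always refer to level $p$. Since $X$ is typical, \eqref{fin} holds. Suppose that $X$ does not decouple at $p$. Then $m$ is nontrivial.

\emph{Step 1: nearby copies.} Let $M_o$ be as in Theorem \ref{sample}. For a joining of two copies of $X$, put $\kappa=\E\,d_{TV}(M^1_o,M^2_o)$, using the same percolation for both. If $j$ is large, then $\kappa>0$ for independent copies.

Take a factor of i.i.d.\ approximation of $X$. As in \cite{RV}, run infinitely many copies of it that share their labels on a Bernoulli set of density $s$. Approximate $M_o$ by a local function, vary $s$ continuously, and pass to a weak limit. For any $\eta>0$ we obtain an invariant exchangeable sequence $X^1,X^2,\dots$ of copies of $X$ with $0<\kappa<\eta$. All its finite subsequences are local, and hence typical.

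Let $\F$ be its de Finetti $\sigma$-field, and write $X=X^1$. Let $\A_e$ be generated by $m_e$ and by all $m_g$ with $g$ in the $q$-cluster behind $e$, pointing towards $e$. Put
\[\Theta=I(\A_e;\A_{\bar e}\mid\F),\qquad\vartheta=I(m_e;m_{\bar e}\mid\F)\le\Theta.\]

\emph{Step 2: the entropy inequality.} Resample each copy independently on the $p$-clusters given its tail, obtaining $X^{*i}$. We repeat the proof of Theorem \ref{main} for $N$ copies, applying Theorem \ref{sample}(b) to each. This produces entropy $Nf(X\mid m)$.

Use \eqref{split} at level $q$ and radius $r'$. Let $W_x$ record the $N$ resampled copies on the $r$-ball of $x$ at level $p$, and let it be trivial at constraints that are not kept at level $p$. By \eqref{mono} with radius $0$, the value $f_{r'}(W)$ at level $q$ is at most $f_r(X^{*1},\dots,X^{*N})$ at level $p$.

Divide by $N$ and let $N\to\infty$. The copies are i.i.d.\ given $\F$ and the percolations, so all entropies become conditional on $\F$. Then let $r'\to\infty$. The fields $\A_e$ are determined by $X^*$ on the $q$-cluster behind $e$. Hence for every $r$,
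\begin{equation}\label{rel}
\tfrac d2(1-q)\,\Theta\le f_r(X^*\mid\F)-f(X\mid m).
\end{equation}

The law of $X^*$ on $B_j(o)$ given $\F$ is $\E[M_o\mid\F]$, which is within $\eta$ of $M_o$ on average. So we can make $\Theta$ arbitrarily small by choosing $r$, then $j>r$, then $\eta$.

Given $m$, the process $X^*$ on a cluster is independent of $\F$. By \eqref{chain} it therefore satisfies \eqref{fin} conditionally on $\F$. The proof of Lemma \ref{compl} applies conditionally and gives $f(X^*\mid\F)-f(X\mid m)\le d\vartheta/2$. Letting $r\to\infty$ in \eqref{rel}, we get
\begin{equation}\label{rev}
(1-q)\,\Theta\le\vartheta.
\end{equation}

\emph{Step 3: $\vartheta=o(\Theta)$ as $\Theta\to0$.} Fix $R$ and put $\rho=(p/q)^R$. Let $e$ be $q$-open. Let $\partial_1,\partial_2$ be as in Lemma \ref{sparse}, restricted to the $q$-cluster of $e$. Put $Y_w=m_w$, and let $S$ consist of those $w$ whose starting point is joined to $e$ by a $p$-open path. By Lemma \ref{tails}, $Y_{S_1}$ and $Y_{S_2}$ generate $m_e$ and $m_{\bar e}$. The same lemma gives $\A_{\bar w}=\bigvee_{w'\ne w}\A_{w'}$. So, given the $q$-cluster, $S$ is independent of all the fields $\A_w$ and $\A_{\bar w}$.

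Condition on $\F$. Let $I_w$ be the resulting mutual information of $\A_w$ and $\A_{\bar w}$, and let $\Gamma_w$ be their density. Put $\omega_w=(\log\Gamma_w-1)^+$. Then $\E I_w=\Theta$ and $\E\omega_w\lesssim\Theta$. In the notation of Lemma \ref{shearer}, we have $\tau\le\sum_wI_w$ and $\Pp(K>M)\lesssim\Theta/\log M$.

Fix $\tau_0>0$. The chain rule gives $I(Y_{S_1};Y_{S_2})\le\min_i\sum_{w\in S_i}I_w$. If $\Theta$ is small, the event $\tau>\tau_0$ is rare. Averaging over $S$ and using Lemma \ref{sparse}, this event contributes $O(\rho\Theta)$ to $\vartheta$.

On the event $\tau\le\tau_0$ we apply Lemma \ref{shearer}, and we must bound its middle term. For either $i$, the chain rule writes $\log K_S$ as a sum over $w\in S_i$ of terms $\log\Gamma'-\log\Gamma''$. Here $\Gamma'$ and $\Gamma''$ are densities between $Y_w$ and some of the other variables. So they are conditional expectations of $\Gamma_w$ under the product law $P_0$ of $\A_w$ and $\A_{\bar w}$. Using $x\log(y/x)\le y$, for $b\ge2$ we get
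\begin{align*}
\E(-\log\Gamma''-b)^+&\le e^{-b}P_0(\Gamma''<e^{-b})\lesssim e^{-b}I_w,\\
\E(\log\Gamma'-\log^+\Gamma_w-b)^+&\le e^{-b}\,\E_0[\Gamma';\Gamma'>e^b]\lesssim e^{-b}I_w.
\end{align*}
Therefore
\[\E[\log(1+K_S);K>M]\le\E\Big[\min_i\sum_{w\in S_i}\omega_w;\,K>M\Big]+O_R\Big(\frac b{\log M}+e^{-b}\Big)\Theta.\]
By Lemma \ref{sparse}, the first term on the right is $O(\rho\Theta)$. Choose $R$, then $b$, then $M$, then $\tau_0$. This proves Step 3. With \eqref{rev}, it shows that $\Theta=0$ once $\Theta$ is small enough.

\emph{Step 4: the tail is determined by $\F$.} Since $\Theta=0$, the fields $m_w$ at any fixed depth of the $q$-cluster behind $e$ are independent given $\F$. Let $g$ be a bounded $m_e$-measurable function, centered given $\F$ and the percolations. Obtain $g'$ by resampling which of the $q$-open edges at depth $R$ are $p$-open. By measurability in the percolation, $g'\to g$ in $L^2$ as $R\to\infty$.

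Both functions depend only on the independent fields $m_w$ at depth $R$. The function $g'$ uses each of them with conditional probability at most $p/q$. The Efron--Stein decomposition gives $\E gg'\le\sqrt{p/q}\,\E g^2$. Hence $g=0$.

So $M_o$ is a function of $\F$ and the percolations, and it is the same function for all copies. This contradicts $\kappa>0$.
\end{proof}

Our proof gives no bound on the radius of the algorithm. Also, the examples that are sharp for each $d$ use inputs. Two questions remain.

\begin{question}
Can the radius in Theorem \ref{half} be bounded explicitly in terms of the degree, the number of colors and the error? Is $2d-2$ optimal for every $d$ for processes without inputs?
\end{question}

\end{document}
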